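\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Lot}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\gldim}{gl\,dim}

\title{Resolution quivers and the global dimension of tiled orders}
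\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A tiled order of $n\times n$ matrices over a discrete valuation ring is specified by a matrix of integer exponents. Tarsy conjectured in 1970 that its global dimension, when finite, is less than $n$. Fujita disproved this, Jansen and Odenthal reached $2n-8$, and the problem of finding a correct bound remained. We show that no computable function of $n$ is a bound, even if all exponents are $0$, $1$ or $2$. One step of the construction resembles the removal of leaves which Hanson and Igusa use for Nakayama algebras. It also gives a tiled order of infinite finitistic dimension.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\cO$ be a discrete valuation ring with uniformizer $\pi$, residue field $k$ and fraction field $K$. A \emph{tiled order} of \emph{size} $n$ is a subring $\Lambda=(\pi^{m_{ab}}\cO)$ of $M_n(K)$. The \emph{exponents} $m_{ab}$ are integers with $m_{aa}=0$ and $m_{ab}+m_{bc}\ge m_{ac}$. These rings are close relatives of the cyclic Nakayama algebras, which are quotients of hereditary tiled orders over $k[[\pi]]$. Tarsy \cite{Tarsy} conjectured that an order in $M_n(K)$ of finite global dimension has global dimension at most $n-1$. For tiled orders, some bound exists.

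\begin{introthm}[Jategaonkar \cite{Jat74}]\label{A}
Up to conjugation, only finitely many tiled orders of size $n$ have finite global dimension.
\end{introthm}

So there is a largest finite global dimension $d(n)$ of a tiled $\cO$-order of size $n$. Linear bounds hold for triangular tiled orders \cite{Jat73} and for those with exponents $0$ and $1$ \cite{KK}. Fujita \cite{Fuj90} showed that Tarsy's bound fails for $n\ge6$, and Rump \cite{Rump} brought posets and cell complexes into the subject. The fastest growing family known to us is the following.

\begin{introthm}[Jansen--Odenthal \cite{JO}]\label{B}
For every even $n\ge8$ there is a tiled order of size $n$ and global dimension $2n-8$.
\end{introthm}

See \cite{Fuj02,FO} for later work. What is left of Tarsy's conjecture is the problem of bounding $d(n)$, and these examples do not exclude a linear bound. We prove that there is no linear, polynomial or other effective bound.

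\begin{introthm}\label{C}
For every discrete valuation ring $\cO$, the function $d(n)$ is not bounded above by any computable function. This remains true if only the exponents $0,1,2$ are allowed. Moreover, no algorithm decides from a matrix of such exponents whether the tiled order has finite global dimension.
\end{introthm}

One step of our proof resembles an idea of Hanson and Igusa \cite{HI}, who trace it to \c{S}en. Syzygies over a Nakayama algebra are controlled by Gustafson's function \cite{Gus}, whose graph is Ringel's resolution quiver \cite{Rin}. In \cite{HI} the leaves of this quiver are removed one at a time. This preserves finiteness of global dimension because all second syzygies come from the smaller algebra. Here we prescribe how syzygies should move, and add five vertices to complete the data to a tiled order. Four of them can be removed as leaves and the fifth is their root, so they disappear after two steps. The motion on the other vertices is arranged to follow the configurations of a Turing machine.

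The finitistic dimension conjecture for finite dimensional algebras was recently disproved in \cite{OAI}. Our construction, which does not rely on that result, shows that it also fails for tiled orders. For earlier work on finitistic dimensions of orders see \cite{GH}.

\begin{introthm}[Corollary \ref{cor:findim}]\label{D}
There is a matrix of exponents $0,1,2$ whose tiled order, over every discrete valuation ring, has finite length modules of arbitrarily large finite projective dimension.
\end{introthm}

\section{Tiled Order of a Span}

All posets are finite. The incidence algebra $kP$ of a poset $P$ has basis $e_{ab}$ for $a\le b$, and we put $e_a=e_{aa}$. A right module $N$ is a covariant functor on $P$, with $N(a)=Ne_a$. Left modules are contravariant functors. Let $\cD(P)$ be the bounded derived category of finite dimensional right $kP$-modules. Complexes are graded homologically.For a down-set $I\subseteq P$, let $k_I$ be the left module which is constant equal to $k$ on $I$ and zero elsewhere. Put $C(I;N)=N\Lot_{kP}k_I$. This is the total complex of the chain complex with terms
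\begin{equation}\label{eq:bar}
\bigoplus_{a_0<\cdots<a_i\text{ in }I}N(a_0).
\end{equation}
If $I$ has a greatest element $a$, then $k_I=kPe_a$ and $C(I;N)\cong N(a)$. We write $P^+$ for $P$ with a new greatest element $t_P$. Modules on $P$ are extended to $P^+$ by zero.

\begin{define}
A \emph{span} over $P$ consists of a poset $G$ and order preserving maps $f:G\to P^+$ and $g:G\to P$. Its \emph{functor} is $\Phi=g_!f^*:\cD(P)\to\cD(P)$, where
\[
(f^*N)(y)=N(f(y)),\qquad (g_!N')(b)=C(g^{-1}(P_{\le b});N').
\]
\end{define}

\begin{define}\label{def:order}
Given a span, let $L$ be the disjoint union $P^+\sqcup G^+\sqcup\{c\}$ with a least element $\bot$ and a greatest element $\top$ adjoined. For $b\in L$ let
\[
I(b)=\begin{cases}
L& b\in\{\top,c,t_P,t_G\},\\
\{\bot,c\}& b=\bot,\\
\{\bot,c\}\cup G^+\cup P^+_{\le f(b)}& b\in G,\\
\{\bot,c\}\cup P^+\cup g^{-1}(P_{\le b})& b\in P.
\end{cases}
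\]
The \emph{tiled order of the span} has rows and columns indexed by $L$, and exponents
\[
m_{ab}=\begin{cases}0& a\le b,\\ 1& a\not\le b\text{ and }a\in I(b),\\ 2& a\notin I(b).\end{cases}
\]
Its size is $n=|P|+|G|+5$.
\end{define}

Each $I(b)$ is a down-set containing $b$, and $I(b)\subseteq I(b')$ for $b\le b'$. This gives the triangle inequality for exponents whose sum is $0$ or $1$. The other cases are automatic.

\begin{rem}\label{rem:gamma}
When $I(b)$ has a greatest element, call it $\gamma(b)$. This partial function plays the role of Gustafson's function. On the five \emph{auxiliary vertices} $\bot,c,t_P,t_G,\top$ its graph is
\[
\bot\to c\to\top,\qquad t_P\to\top,\qquad t_G\to\top,\qquad \top\to\top.
\]
As in \cite{HI}, a \emph{leaf} of a quiver is a vertex at which no arrow ends. Two rounds of leaf removal reduce this graph to the loop at $\top$.
\end{rem}

\begin{ex}\label{ex:quiver}
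A finite quiver gives a span: $P$ and $G$ are the sets of vertices and arrows, with the discrete order, and $f,g$ are source and target. Then $(\Phi N)(b)=\bigoplus_{a\to b}N(a)$. So $\Phi^j=0$ exactly when $j$ rounds of leaf removal exhaust the quiver. For one vertex $v$ with a loop $y$, the exponents in the order $\bot,c,v,t_P,y,t_G,\top$ are
\[
\begin{pmatrix}
0&0&0&0&0&0&0\\
1&0&1&1&1&1&0\\
2&1&0&0&1&1&0\\
2&1&1&0&2&1&0\\
2&1&1&1&0&0&0\\
2&1&2&1&1&0&0\\
2&1&2&1&2&1&0
\end{pmatrix}.
\]
Comparing rows, we see that $e_v\Lambda/e_{t_P}\Lambda$ has top $S_v$ and socle $S_y$, while $e_y\Lambda/e_{t_G}\Lambda$ has top $S_y$ and socle $S_v$. Up to modules of projective dimension one, each of these simples is the syzygy of the other.
\end{ex}

\section{Resolution Quiver of a Machine}

In Example \ref{ex:quiver}, a nilpotent $\Phi$ satisfies $\Phi^{|P|}=0$. To go further we use infinite quivers which have a finite description.

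A \emph{stack} is an infinite sequence of symbols $0,1$. The instruction $\mathrm{push}_\epsilon$ puts $\epsilon$ in front of the sequence. The instruction $\mathrm{pop}_\epsilon$ can be executed only when the first symbol is $\epsilon$, and deletes that symbol.

\begin{define}
A \emph{machine} $\cM$ is a nonempty finite quiver in which each arrow is labeled by one of these four instructions and by a stack number $1$ or $2$. Let $|\cM|$ be the total number of vertices and arrows.

The \emph{resolution quiver} $R(\cM)$ has as vertices the triples $(v,w_1,w_2)$, where $v$ is a vertex of $\cM$ and $w_1,w_2$ are stacks. Each arrow $v\to v'$ whose instruction can be executed on $(w_1,w_2)$, with result $(w_1',w_2')$, gives an arrow $(v,w_1,w_2)\to(v',w_1',w_2')$. The \emph{depth} $h(\cM)$ is the supremum of the lengths of the paths in $R(\cM)$.
\end{define}

Thus $h(\cM)<j$ if and only if $j$ rounds of leaf removal exhaust $R(\cM)$. For a given $j$ this can be decided, since only the first $j$ symbols of each stack matter.

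\begin{ex}\label{ex:machines}\
\begin{enumerate}
\item An oriented $2$-cycle labeled $\mathrm{push}_0$ and $\mathrm{pop}_1$, on the same stack, has depth $2$.
\item A loop labeled $\mathrm{pop}_0$ has infinite depth. A stack beginning with $0^m1$ survives exactly $m$ steps. This is the machine behind Theorem \ref{D}.
\end{enumerate}
\end{ex}

A \emph{configuration} of a Turing machine consists of any state, a head position and an arbitrary infinite tape.

\begin{thm}[Hooper \cite{Hoo}]
No algorithm decides whether a Turing machine has a configuration from which it runs forever.
\end{thm}

\begin{cor}\label{cor:hooper}
No algorithm decides whether a machine has finite depth.
\end{cor}

\begin{proof}
Take a Turing machine with $q\ge2$ letters, and encode them as $0,10,\dots,1^{q-2}0,1^{q-1}$. Every stack then decodes uniquely. Keep the tape to the left of the head in stack $1$ and the rest in stack $2$.

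A transition which replaces $a$ by $a'$ and moves right becomes a path, with new interior vertices, which pops the code of $a$ from stack $2$ and pushes the code of $a'$ on stack $1$. A move to the left becomes one path for each letter $b$. This path replaces $a$ by $a'$ on stack $2$, pops $b$ from stack $1$ and pushes $b$ on stack $2$.

The resulting $\cM$ has finite depth if and only if the runs of the Turing machine have bounded length. Configurations with the head at the origin form a compact space, and those which run at least $j$ steps form a closed subset. So the lengths are unbounded if and only if some run is infinite.
\end{proof}

\section{Comparison of Orders and Machines}

Theorem \ref{C} is a consequence of the following statement, whose proof takes up this section.

\begin{prop}\label{prop:main}
There are a constant $\kappa$ and an algorithm which assigns a span to each machine $\cM$, so that over every $\cO$ the tiled order $\Lambda(\cM)$ of the span has these properties.
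\begin{enumerate}
\item Its size is at most $\kappa|\cM|$.
\item $\gldim\Lambda(\cM)\ge2h(\cM)$.
\item If $h(\cM)<\infty$ then $\gldim\Lambda(\cM)<\infty$.
\end{enumerate}
\end{prop}

\begin{rem}\label{rem:implies}
Here is how Theorem \ref{C} follows. By (2) and (3), $\Lambda(\cM)$ has finite global dimension exactly when $\cM$ has finite depth. This is undecidable by Corollary \ref{cor:hooper}. Now suppose that a computable function $\beta(n)$ bounds the finite global dimensions of the tiled orders of size $n$ with exponents $0,1,2$. If $n$ is the size of $\Lambda(\cM)$, then $h(\cM)$ is finite if and only if $h(\cM)\le\beta(n)$. The last condition is decidable, a contradiction.
\end{rem}

\subsection{Syzygies over $\Lambda$}

Let $\Lambda$ be the tiled order of a span. It is noetherian and semiperfect. So the projective dimension of a finitely generated module is detected by $\Tor$ with simple left modules, and $\gldim\Lambda$ is the largest projective dimension of a simple right module.

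The incidence algebra $\cO L$ is a subring of $\Lambda$. The ideal $J=\Lambda\cap\pi M_n(\cO)$ lies in the radical and $\Lambda/J=kL$. We view $kL$-modules as $\Lambda$-modules in this way. The simple modules are the $S_a$ for $a\in L$. The $kL$-bimodule $X=J/\pi^2M_n(\cO)$ has $Xe_b=k_{I(b)}$. For $M\in\cD(L)$ we put
\[
FM=M\Lot_{kL}X,\qquad\text{so that}\qquad (FM)(b)=C(I(b);M).
\]

Call $M$ \emph{good} if $M(\top)$ is acyclic and $M\cong\widetilde M\otimes_{\cO}k$ for a bounded complex $\widetilde M$ of finitely generated projective $\cO L$-modules. Since $\cO L$ has finite global dimension, a bounded complex of $\cO L$-modules which are free of finite rank over $\cO$ serves equally well. Thus $S_a$ is good for $a\ne\top$. If $M$ is good then so is $FM$. Indeed $(FM)(\top)\cong M(\top)$, and $X$ lifts to the $\cO L$-bimodule spanned by the $e_{ab}$ with $a\in I(b)$.

The next lemma is a version for orders of a known formula for trivial extensions; see \cite{MY}.

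\begin{lem}\label{lem:tor}
Let $M$ be a good $kL$-module. If $F^jM\ne0$ then $\pd_\Lambda M\ge j$. If $F^jM=0$ for some $j$ then $\pd_\Lambda M<\infty$.
\end{lem}

\begin{proof}
First let $M$ be any good complex. By Nakayama's lemma $\widetilde Me_\top$ is acyclic. As a left $\cO L$-module, $\pi^2M_n(\cO)$ is isomorphic to $(\cO Le_\top)^n$. Hence $\widetilde M\otimes_{\cO L}\pi^2M_n(\cO)$ is acyclic. Tensoring $\widetilde M$ with $0\to X\to\Lambda/\pi^2M_n(\cO)\to kL\to0$ therefore gives a triangle of complexes of $\Lambda$-modules
\[
FM\to\widetilde M\otimes_{\cO L}\Lambda\to M\to FM[1].
\]
Apply $-\Lot_\Lambda kL$. The middle term becomes $M$, and the map $M\to M\Lot_\Lambda kL$ is split by multiplication. So
\[
M\Lot_\Lambda kL\cong M\oplus(FM\Lot_\Lambda kL)[1].
\]
If $M$ is a module, the complexes $F^jM$ have no homology in negative degrees. By iteration, for every simple left module $S$,
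\[
\Tor_i^\Lambda(M,S)\cong\bigoplus_{j=0}^i\Tor_{i-j}^{kL}(F^jM,S).
\]
The lowest nonzero homology of $F^jM$ gives a nonzero summand for some $S$ and some $i\ge j$. This proves the first claim. The second follows because $kL$ has finite global dimension.
\end{proof}

We now remove the leaves. Call $M\in\cD(L)$ \emph{pruned} if it is acyclic at all five auxiliary vertices.

\begin{lem}\label{lem:leaves}
If $M(\top)$ is acyclic then $F^2M$ is pruned. If $M$ is pruned then so is $FM$, and
\[
(FM)|_G\cong f^*(M|_P),\qquad (FM)|_P\cong g_!(M|_G).
\]
\end{lem}

\begin{proof}
For an auxiliary vertex $b$ we have $(FM)(b)\cong M(\gamma(b))$. The assertions about being pruned follow from Remark \ref{rem:gamma}.

Represent a pruned $M$ by a minimal complex of projectives. The projective $e_\bot kL$ does not occur, since $M(\bot)$ is acyclic. For $b\in P\cup G$ we have $\top\notin I(b)$, so $e_\top kL$ contributes nothing to $C(I(b);M)$. Each other projective restricts to a projective on one of $P^+$, $G^+$, $\{c\}$. Hence, naturally in $b$,
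\[
C(I(b);M)\cong C(I(b)\cap P^+;M|_{P^+})\oplus C(I(b)\cap G^+;M|_{G^+})\oplus M(c).
\]
For $b\in G$ the three summands are $M(f(b))$, $M(t_G)$ and $M(c)$. For $b\in P$ they are $M(t_P)$, $g_!(M|_G)(b)$ and $M(c)$. The values at auxiliary vertices are acyclic.
\end{proof}

\begin{prop}\label{prop:transfer}
Let $\Lambda$ and $\Phi$ be the tiled order and the functor of a span over $P$.
\begin{enumerate}
\item Let $N$ be the reduction modulo $\pi$ of an $\cO P$-module which is free of finite rank over $\cO$. Extend it by zero to $L$. If $\Phi^jN\ne0$ then $\pd_\Lambda N\ge2j$. If $\Phi^jN=0$ then $\pd_\Lambda N<\infty$.
\item If $\Phi^j\ne0$ then $\gldim\Lambda\ge2j$. If $\Phi^j=0$ then $\gldim\Lambda<\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The module $N$ is good and pruned. By Lemma \ref{lem:leaves}, $F^{2j}N$ is pruned, restricts to $\Phi^jN$ on $P$ and vanishes on $G$. Apply Lemma \ref{lem:tor}.

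(2) If $\Phi^j\ne0$, it is nonzero on some simple module and (1) applies. Suppose $\Phi^j=0$. For pruned $M$, both $F^{2j}M$ and $F^{2j+1}M$ vanish on $P$, so $F^{2j+1}M=0$. Thus $F^{2j+3}S_a=0$ and $\pd S_a<\infty$ for all $a\ne\top$. Finally, $e_\bot\Lambda/\pi e_\bot\Lambda$ has projective dimension one and has each simple exactly once as a composition factor. So $\pd S_\top<\infty$ as well.
\end{proof}

\subsection{Topology of spans}

Next we need a supply of functors which come from spans. A span is a topological object, so we work with spectra in place of chain complexes.

For a poset $T$, let $\cS(T)$ be the $\infty$-category of functors from $T$ to finite spectra. We use the following standard facts \cite{HTT,HA}. The homotopy category $h\cS(T)$ is triangulated, and a functor $T'\to\cS(T)$ is the same as an object of $\cS(T\times T')$. Taking chains gives an exact functor $C_*$ from $h\cS(T)$ to the bounded derived category of finitely generated $\Z T$-modules. Coherent diagrams of pointed spaces can be rectified to strict diagrams of pointed Kan complexes. Finally, finite spectra form the colimit of the $\infty$-category of finite pointed spaces under suspension.

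\begin{lem}\label{lem:posets}
For $B\in\cS(T)$ there are $e\ge0$ and a functor $Z$ from $T$ to finite posets with base point, whose reduced chain complex is isomorphic to $C_*B[e]$ in the derived category of $\Z T$.
\end{lem}

\begin{proof}
The nerve of $T$ is finite, so some suspension $B[e]$ comes from a diagram $Y$ of pointed Kan complexes of finite homotopy type.

Any map $H\to Y(t)$ from a finite simplicial set factors through a weak equivalence $Y'\to Y(t)$ with $Y'$ finite. To see this, start with any weak equivalence $Y_0\to Y(t)$ with $Y_0$ finite, and fill horns to factor it through a trivial fibration $Y_1\to Y(t)$. Then $H$ lifts to $Y_1$, and its image involves only finitely many of the fillings.

Proceeding upward in $T$, apply this to the pointed colimit $H=\operatorname{colim}_{t'<t}Y'(t')$ to define $Y'(t)$. We get a diagram $Y'$ of finite pointed simplicial sets with a natural weak equivalence to $Y$. Thomason's functor $c\,\mathrm{Sd}^2$ takes a finite simplicial set to a finite poset, takes a point to a point, and preserves the weak homotopy type naturally \cite{ThoCat}. Put $Z=c\,\mathrm{Sd}^2Y'$.
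\end{proof}

\begin{prop}\label{prop:realize}
For $B\in\cS(P^{op}\times P)$ there are $e\ge0$ and a span over $P$ whose functor, over every field $k$, is $\Phi N\cong N\Lot_{kP}C_*(B;k)[e]$.
\end{prop}

\begin{proof}
Take $Z$ from Lemma \ref{lem:posets}. Using the base points, extend it to $(P^+)^{op}\times P$ by letting $Z(t_P,b)$ be a point. Let $G$ be the set of triples $(a,b,z)$ with $a\in P^+$, $b\in P$ and $z\in Z(a,b)$. Declare $(a,b,z)\le(a',b',z')$ if $a\le a'$, $b\le b'$ and the images of $z,z'$ in $Z(a,b')$ satisfy $z\le z'$. This is a partial order. Let $f,g$ be the first two projections.

Put $G(a,b)=\{y\in G: a\le f(y),\ g(y)\le b\}$. By \eqref{eq:bar}, $\Phi N$ is the tensor product over $kP^+$ of $N$ with the complex of bimodules $C_*(G(-,-);k)$, whose terms are projective on the left. Sending $(a',b',z)$ to the image of $z$ gives a natural order preserving map $G(a,b)\to Z(a,b)$. It has the section $z\mapsto(a,b,z)$. It is a homotopy equivalence because
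\[
(a',b',z)\le(a',b,z)\ge(a,b,z),
\]
where $z$ also stands for its images. So $\Phi N\cong N\Lot_{kP^+}C_*(Z;k)$.

The base points split $C_*(Z;k)$ into the constant bimodule $k$ and the reduced chains. The first summand contributes $N(t_P)=0$. The second vanishes at $t_P$, so it contributes $N\Lot_{kP}C_*(B;k)[e]$.
\end{proof}

\subsection{A poset which holds a stack}

It remains to find bimodules which behave like push and pop.

\begin{prop}\label{prop:stack}
There are a nonempty poset $P$ and complexes of $\Z P$-bimodules $A_0,A_1,B_0,B_1$, each the chain complex of an object of $\cS(P^{op}\times P)$, with these properties.
\begin{enumerate}
\item $A_0$ and $A_1$ are bimodules which are free of finite rank on the left.
\item $A_\epsilon\Lot_{\Z P}B_\delta=0$ for $\epsilon\ne\delta$.
\item The homology of $A_\epsilon\Lot_{\Z P}B_\epsilon$ is the bimodule $\Z P$ in degrees $0$ and $1$, and is zero otherwise.
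\end{enumerate}
\end{prop}

The plan is to find a poset of size polynomial in $\ell$ whose modules can encode those of any poset $Q$ which has no four element chain and at most $2^\ell$ pairs $a\le b$. For large $\ell$ it can then encode two copies of itself. Recovering a finite presentation from a directed algebra by localization is due to Neeman, Ranicki and Schofield \cite{NRS}. Replacing a summand $Y$ by $Y\oplus Y[1]$ is a standard device; see \cite{ThoTri}. We believe that \cite{OAI} combines these two devices in a similar way, and we claim no novelty for that combination.

We begin with a monoid $U_\ell$ which acts on three registers of $\ell$ bits. Products are read left to right. For each of the $3\ell$ bits and each value $0,1$ there is a generator, called a \emph{setter}, which is meant to assign that value to that bit. For $s\in\Sigma=\{0,1\}^\ell$, let $[s]_i$ be the product of the $\ell$ setters which write $s$ in register $i$. Let $z=[0]_1[0]_2[0]_3$. There are five more generators $x_1,x_2,x_3,r,p$. The relations are as follows, where $\sigma,\tau$ are setters and registers are numbered modulo $3$.
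\begin{enumerate}
\item[(a)] $\sigma\tau=\tau$ if $\sigma,\tau$ set the same bit, and $\sigma\tau=\tau\sigma$ otherwise.
\item[(b)] $\sigma x_i\sigma=\sigma x_i$. Also $\sigma x_i=x_i\sigma$ if $\sigma$ does not belong to register $i$.
\item[(c)] $zr=z=rz$, $x_ir=rx_{i+1}$ and $\sigma r=r\sigma'$, where $\sigma'$ is the corresponding setter of the next register.
\item[(d)] $x_1x_2p=x_3p$.
\end{enumerate}

Let $Q$ be a nonempty poset with at most $2^\ell$ pairs $a\le b$. Choose a surjection $s\mapsto\bar s$ from $\Sigma$ to the basis $\{e_{ab}\}$ of $\Z Q$. Let $\Omega$ be the ring of $\Sigma^3\times\Sigma^3$ matrices over $\Z Q$, acting on the right of the module $V$ of row vectors. Define $\rho:U_\ell\to\Omega$ as follows. A setter acts by the matrix of its intended map $\Sigma^3\to\Sigma^3$, and $r$ by that of $(s_1,s_2,s_3)\mapsto(s_3,s_1,s_2)$. The matrices $\rho(x_i)$ and $\rho(p)$ are diagonal. At $(s_1,s_2,s_3)$, the entry of $\rho(x_i)$ is $\bar s_i$, and the entry of $\rho(p)$ is $1$ if $\bar s_1\bar s_2=\bar s_3$ and $0$ otherwise. The relations (a)--(d) hold by inspection.

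\begin{lem}\label{lem:monoid}
There are elements $\xi_{ab}\in U_\ell$, for $a\le b$ in $Q$, with $\rho(\xi_{ab})=e_{ab}\rho(z)$ and the following property. Suppose that $\rho$ factors as a monoid map from $U_\ell$ to a ring $\Omega'$, followed by a ring map $\Omega'\to\Omega$ which sends only units to units. Then $\xi_{ab}\xi_{bb'}=\xi_{ab'}$ in $\Omega'$ whenever $a\le b\le b'$.
\end{lem}

\begin{proof}
By (c),
\[
z[s]_ix_iz=z[s]_ix_irz=zr[s]_{i+1}x_{i+1}z=z[s]_{i+1}x_{i+1}z.
\]
Call this element $\xi_s$. Then $\rho(\xi_s)=\bar s\rho(z)$. For each pair $a\le b$ choose $s$ with $\bar s=e_{ab}$, and let $\xi_{ab}=\xi_s$.

Suppose $\bar s_1\bar s_2=\bar s_3$ and put $w=[s_1]_1[s_2]_2[s_3]_3$. By (a) we have $z^2=z$, $zw=w$, and $w\sigma=w$ for every factor $\sigma$ of $w$. The first relation in (b) then gives $wx_iw=wx_i$. The second lets us move the setters of the other two registers past $x_i$, so $wx_iz=zwx_iz=\xi_{s_i}$. Using (d), we get
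\[
\xi_{s_1}\xi_{s_2}\,wpz=wx_1wx_2wpz=wx_1x_2pz=wx_3pz=wx_3wpz=\xi_{s_3}\,wpz.
\]
Since $\xi_sz=\xi_s$, it follows that $(\xi_{s_1}\xi_{s_2}-\xi_{s_3})(wpz+1-z)=0$ in $\Omega'$. Our assumption on $s_1,s_2,s_3$ gives $\rho(wpz)=\rho(z)$. So the second factor maps to $1\in\Omega$. It is therefore a unit and can be canceled.
\end{proof}

\begin{lem}\label{lem:lift}
Let $\cV$ be a Verdier quotient of $h\cS(T)$, and let $Q$ be a poset with no chain of four elements. Every functor $Q\to\cV$ is isomorphic to one induced by an object of $\cS(T\times Q)$.
\end{lem}

\begin{proof}
Let $B'$ be the given functor. We first lift it to a functor $B:Q\to h\cS(T)$, by induction on $|Q|$. Let $b$ be maximal and suppose $B$ is defined on $Q\setminus\{b\}$. The finitely many maps $B(a)\to B'(b)$ in $\cV$, for $a<b$, have a common denominator $B'(b)\to Y$. So they are given by maps $B(a)\to Y$ in $h\cS(T)$. For $a<a'<b$, the two resulting maps $B(a)\to Y$ agree in $\cV$. One further denominator $Y\to Y'$ makes all these pairs agree in $h\cS(T)$. Put $B(b)=Y'$.

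Now choose an edge of the $\infty$-category $\cS(T)$ for each relation $a<b$, and a $2$-simplex for each commuting triangle $a<a'<b$. The nerve of $Q$ has dimension at most two, so these choices define a map from it to $\cS(T)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stack}]
\emph{The poset.} Let $\Gamma\subseteq U_\ell$ consist of $1$, the generators, and all initial segments of both sides of the defining relations. Then $|\Gamma|=O(\ell^2)$. A map $\phi$ from $\Gamma$ to a monoid extends to a homomorphism on $U_\ell$, provided $\phi(1)=1$ and $\phi(\alpha)\phi(\beta)=\phi(\alpha\beta)$ whenever $\alpha,\beta,\alpha\beta\in\Gamma$.

Form a $2$-dimensional complex with vertices $0,1,2$. It has an edge $(ij,\alpha)$ from $i$ to $j$ for all $i<j$ and $\alpha\in\Gamma$. It has a triangle with edges $(01,\alpha)$, $(12,\beta)$, $(02,\alpha\beta)$ whenever $\alpha,\beta,\alpha\beta\in\Gamma$. Let $P$ be its poset of faces, which depends only on $\ell$. The poset $Q=P\sqcup P$ has no chain of four elements and has at most $14|P|=O(\ell^4)$ pairs $a\le b$. Fix $\ell$ so large that this number is at most $2^\ell$, and take $\rho$, $V$ and $\xi_{ab}$ for this $Q$.

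\emph{Push.} For faces $u\le v$, let $\lambda(u,v)\in\Gamma$ be the label of the edge of $v$ from the last vertex of $u$ to the last vertex of $v$. Let $\lambda(u,v)=1$ if these vertices coincide. Then $\lambda(u,v)\lambda(v,v')=\lambda(u,v')$. So there is a $\Z Q$-$\Z P$-bimodule $A$ with $Ae_u=V$ for all $u$, on which $e_{uv}$ acts by $\rho(\lambda(u,v))$. Every structure map sends basis vectors to basis vectors or to zero. Hence $A$ is the reduced chain complex of a diagram of finite pointed sets.

\emph{Localization.} Consider the exact functor $E=A\Lot_{\Z P}C_*(-)$ from $h\cS(P^{op})$ to the derived category of left $\Z Q$-modules. Let $\cV=h\cS(P^{op})/\ker E$. The induced functor on $\cV$, also called $E$, has zero kernel. Taking cones, we see that it reflects isomorphisms.

Let $\bS_u\in\cS(P^{op})$ be the sphere spectrum on $P_{\le u}$ and zero elsewhere. Then $E(\bS_u)=V$. The canonical map $\bS_u\to\bS_v$ is invertible in $\cV$ when $\lambda(u,v)=1$. So the edge $v=(ij,\alpha)$ gives a morphism
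\[
\phi_{ij}(\alpha):\ \bS_i\to\bS_v\xleftarrow{\ \cong\ }\bS_j
\]
in $\cV$, which $E$ sends to $\rho(\alpha)$. Composing left to right, the triangles give $\phi_{01}(\alpha)\phi_{12}(\beta)=\phi_{02}(\alpha\beta)$. Identify $\bS_0,\bS_1,\bS_2$ using the isomorphisms $\phi_{01}(1)$ and $\phi_{12}(1)$. The triangles with $\alpha=1$ or $\beta=1$ then show that $\phi_{01}=\phi_{02}=\phi_{12}$. We obtain a homomorphism $U_\ell\to\End_{\cV}(\bS_0)$ which lifts $\rho$. By Lemma \ref{lem:monoid}, the equations $\xi_{ab}\xi_{bb'}=\xi_{ab'}$ hold in $\End_{\cV}(\bS_0)$.

\emph{Pop.} The idempotent completion of $\cV$ is triangulated and contains $\cV$ as a full triangulated subcategory \cite{BS}. In it, let $Y_a$ be the image of the idempotent $\xi_{aa}$. The maps $\xi_{ab}$ make $Y$ a functor on $Q$. Since $\rho(\xi_{ab})=e_{ab}\rho(z)$ and $\rho(z)$ is an idempotent integer matrix of rank one, we have $E(Y_a)\cong\Z Qe_a$, naturally in $a$.

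The object $Y_a\oplus Y_a[1]$ is isomorphic to the cone of $1-\xi_{aa}$, which lies in $\cV$. So $Y\oplus Y[1]$ is isomorphic to a functor $Q\to\cV$. Lift it to $\cS(P^{op}\times Q)$ by Lemma \ref{lem:lift}, and let $B$ be the chain complex of the lift. Then the homology of $A\Lot_{\Z P}B$ is the bimodule $\Z Q$ in degrees $0$ and $1$, and is zero otherwise. Decompose $A=A_0\oplus A_1$ and $B=B_0\oplus B_1$ according to $\Z Q=\Z P\times\Z P$. This gives (1), (2) and (3).
\end{proof}

From now on $P$ is this poset, and we apply $-\Lot_\Z k$ to the four complexes. The homology in (3) is free over $\Z$, so (1)--(3) hold over $k$. To a word $\omega$ in the instructions for one stack we attach a complex of bimodules $W(\omega)$. Replace $\mathrm{push}_\epsilon$ by $A_\epsilon$ and $\mathrm{pop}_\epsilon$ by $B_\epsilon$, and take the derived tensor product over $kP$ in the order of execution.

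\begin{lem}\label{lem:words}
$W(\omega)\ne0$ if and only if $\omega$ can be executed on some stack.
\end{lem}

\begin{proof}
Suppose that $\mathrm{push}_\epsilon$ is immediately followed by $\mathrm{pop}_\delta$ in $\omega$. If $\epsilon\ne\delta$, both conditions fail. If $\epsilon=\delta$, let $\omega'$ be the word with this pair deleted. It can be executed if and only if $\omega$ can. By Proposition \ref{prop:stack}(3) there is a triangle
\[
W(\omega')[1]\to W(\omega)\to W(\omega')\to W(\omega')[2].
\]
A nonzero bounded complex is not isomorphic to its double shift. So $W(\omega)=0$ if and only if $W(\omega')=0$.

By induction we may assume that all pops in $\omega$ precede all pushes. Such a word can be executed. Put matching pushes before it and matching pops after it. The longer word reduces to the empty word by deletions as above, and the empty word gives $kP\ne0$. Hence $W(\omega)\ne0$.
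\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The eight possible labels correspond to the eight complexes of $k(P\times P)$-bimodules $W\otimes_kkP$ and $kP\otimes_kW$, with $W\in\{A_0,A_1,B_0,B_1\}$. These come from diagrams of finite spectra, since $kP$ comes from a diagram of finite sets. By Proposition \ref{prop:realize} each is realized, up to shift, by a span over $P\times P$. We fix these eight spans once and for all. They do not depend on $\cM$ or $\cO$.

Given $\cM$, let $P_\cM$ be the disjoint union of one copy of $P\times P$ for each vertex. Let $G_\cM$ be the disjoint union, over the arrows, of the posets $G$ belonging to their labels. On the part for an arrow $v\to v'$, let $g$ map to the copy at $v'$. Let $f$ map to the copy at $v$, with all the added greatest elements identified. This span is computed from $\cM$ by an algorithm and satisfies (1).

The power $\Phi^j$ of its functor is a direct sum over the paths of length $j$ in $\cM$. Up to shift, the summand of a path is the derived tensor product with $W(\omega_1)\otimes_kW(\omega_2)$, where $\omega_i$ lists its instructions for stack $i$. By Lemma \ref{lem:words}, this is nonzero exactly when the path lifts to $R(\cM)$. So $\Phi^j\ne0$ if and only if $j\le h(\cM)$. Now (2) and (3) follow from Proposition \ref{prop:transfer}(2).
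\end{proof}

By Remark \ref{rem:implies}, Theorem \ref{C} is proved. Example \ref{ex:machines}(2) leads to Theorem \ref{D}.

\begin{cor}\label{cor:findim}
Let $\Lambda$ be the tiled order of a span which realizes $B_0$ as in Proposition \ref{prop:realize}. For every $m$ there is a $\Lambda$-module $N_m$ of finite length with $2m\le\pd N_m<\infty$.
\end{cor}

\begin{proof}
Let $N_m$ be $A_1\otimes_{kP}A_0\otimes_{kP}\cdots\otimes_{kP}A_0$, with $m$ factors $A_0$, as a right $kP$-module. By Proposition \ref{prop:stack}(1) it agrees with the derived tensor product and comes from a $\Z P$-module which is free over $\Z$. Lemma \ref{lem:words} gives $\Phi^mN_m\ne0$ and $\Phi^{m+1}N_m=0$. Apply Proposition \ref{prop:transfer}(1).
\end{proof}

\section{Comments}

In Corollary \ref{cor:findim}, the first syzygy of $N_m$ is free over $\cO$. Its minimal projective resolution therefore stays exact and minimal modulo $\pi$. So the finite dimensional algebra $\Lambda/\pi\Lambda$ also has infinite finitistic dimension, although every entry of its Cartan matrix is $1$.

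Finiteness of the global dimension of a tiled order can depend on the characteristic of $k$ \cite{Rump}. For the orders $\Lambda(\cM)$ it does not, because the eight spans were built from spectra.

We have not estimated $\kappa$, and the orders above are far too large to write down. For small $n$, Theorem \ref{B} remains the best result that we know. It would be interesting to find a tiled order of moderate size whose finite global dimension exceeds $2n-2$, which is Gustafson's bound for Nakayama algebras with $n$ simples \cite{Gus}.

\end{document}
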